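\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}

\title[Sharp Hardy inequalities of every order]{Sharp Hardy and Hardy--Littlewood--Sobolev inequalities of every order\\ on all but finitely many $H$-type groups}
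\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On all but finitely many $H$-type groups we find the best constant and all extremals in the conformal Hardy--Littlewood--Sobolev inequality, for every exponent. We deduce sharp Hardy and trace Hardy inequalities with general weights for the fractional powers $\cL_s$ of the sublaplacian, in the whole range $0<s<n+1$.
\end{abstract}

\maketitle

\section{Introduction and main results}

After Lieb \cite{L} found the best constant in the Hardy--Littlewood--Sobolev inequality on $\R^n$, it was natural to ask for the same on nilpotent groups. On the Heisenberg group this was achieved by Jerison and Lee \cite{JL} for one exponent, and for all exponents by Frank and Lieb \cite{FL}, who expected their method to extend to $H$-type groups. Christ, Liu and Zhang \cite{CLZ1,CLZ2} treated the quaternionic and octonionic Heisenberg groups in part of the range. All of these are Iwasawa groups, and the fractional results rest on a compact symmetry group which diagonalises the operators involved. Most $H$-type groups have no such symmetry \cite{CDKR}.

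Let $N$ be an $H$-type group with Lie algebra $\mathfrak v\oplus\mathfrak z$, where $\dim\mathfrak v=2n$ and $\dim\mathfrak z=m$. Put $D=n+m$, so that the homogeneous dimension is $Q=2D$. The conformally invariant powers of the sublaplacian $\cL$ are
$$
\cL_s=2^s(-\Delta_z)^{s/2}\,\frac{\Gamma\big(\frac12(\cL(-\Delta_z)^{-1/2}+1+s)\big)}{\Gamma\big(\frac12(\cL(-\Delta_z)^{-1/2}+1-s)\big)}.
$$
They are positive for $0<s<n+1$, and $\cL_{n+1}$ has a kernel. For $x=(v,z)\in N$ we write
$$
y=\tfrac14|v|^2,\qquad \zeta(x)=(y,z)\in\R^{m+1},\qquad q(x)=(1+y,z),
$$
and we set
$$
\gamma(s)=\int_N|q|^{-D-s}dx=\frac{(4\pi)^n\pi^{m/2}\Gamma(s)\Gamma(\frac{n+s}2)}{\Gamma(n+s)\Gamma(\frac{D+s}2)},\qquad
C_H=4^s\frac{\Gamma(\frac{n+1+s}2)\Gamma(\frac{D+s}2)}{\Gamma(\frac{n+1-s}2)\Gamma(\frac{D-s}2)}.
$$

From their trace Hardy inequality, Roncal and Thangavelu \cite[Corollary 1.4]{RT} deduced the sharp inequality
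\begin{equation}\label{eq:RT}
(\cL_sf,f)\ge C_H\int_N|f|^2|q|^{-2s}\,dx,\qquad 0<s<1.
\end{equation}
Q. Yang \cite{Y} for $s=1$, and Wang and Yang \cite{WY} for $0<s<1$, strengthened this to a sharp Sobolev inequality on every $H$-type group. Z. Yang \cite{ZY} classified the extremals for $s=1$. These arguments use a ground state representation, which is not available when $s>1$. Our first result removes the restriction on $s$. Let $H^s(N)$ be the completion of $C_0^\infty(N)$ for the norm $(\cL_sf,f)^{1/2}$.

\begin{thm}[Hardy inequality with general weights]\label{thm:H}
There is an absolute constant $n_0$ such that the following holds on every $H$-type group with $n\ge n_0$. Let $0<s<n+1$ and $C_S=C_H\gamma(D)^{s/D}$. For $f\in H^s(N)$ and every nonzero $V\ge0$ in $L^{Q/2s}(N)$,
$$
(\cL_sf,f)\ge C_S\|f\|_{2Q/(Q-2s)}^2\ge\frac{C_S}{\|V\|_{Q/2s}}\int_N|f|^2V\,dx .
$$
The first inequality is an equality exactly when $f$ is a multiple of $|q|^{s-D}$, up to translations and dilations. For $f=|q|^{s-D}$ the second is an equality exactly when $V$ is a multiple of $|q|^{-2s}$.
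\end{thm}

Only finitely many $H$-type groups have $n<n_0$. The weight $V=|q|^{-2s}$ gives \eqref{eq:RT} with its constant. Theorem \ref{thm:H} is the dual form of a part of the next result, which also covers the range $n+1<s<D$, where the kernel is not positive definite.

\begin{thm}\label{thm:HLS}
Let $n\ge n_0$, $0<s<Q/2$ and $p=2Q/(Q+2s)$. Then
$$
\Big|\int_N\int_N\frac{f(x)g(x')}{|\zeta(x'^{-1}x)|^{D-s}}\,dx\,dx'\Big|\le\Lambda\|f\|_p\|g\|_p,\qquad \Lambda=\gamma(s)\gamma(D)^{-s/D}.
$$
For nonzero $f,g$, equality holds if and only if, after a common translation and dilation, both are multiples of $|q|^{-D-s}$.
\end{thm}

We also obtain a trace Hardy inequality of higher order. For sharp trace inequalities of this kind on Heisenberg groups, see Yang and Yu \cite{YY}.

\begin{cor}\label{cor:tr}
Let $N$, $s$, $V$ be as in Theorem \ref{thm:H}. Let $N'\supset N$ be an $H$-type group obtained by adding to $\mathfrak v$ an orthogonal Clifford module of dimension $2j$. Then for $u\in C_0^\infty(N')$,
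$$
(\cL_{s+j}u,u)_{L^2(N')}\ge(4\pi)^j\frac{\Gamma(s+j)}{\Gamma(s)}\,\frac{C_S}{\|V\|_{Q/2s}}\int_N|u|^2V\,dx .
$$
The constant is sharp for $V=|q|^{-2s}$.
\end{cor}

\begin{rem}
We expect these results to hold on every $H$-type group, but we do not prove this. We have not estimated $n_0$, which depends neither on $s$ nor on $m$.
\end{rem}

We follow the second variation scheme of Frank and Lieb, with the test functions of \cite{Y} and the subcritical approximation of Hang and Wang \cite{HW}. The scheme requires an operator inequality. We prove it when $n-s\ge Cm^4$, by a sum of squares and an uncertainty principle in the central variable. We decompose into spherical harmonics in $v$ and use Clifford analysis on a ball, as was done for $s=1$ in \cite{ZY}. For the remaining $s$ we compare with Lieb's Euclidean inequality and then argue locally, cutting functions by height in the spirit of \cite{DEFFL}.

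The paper is arranged as follows. Section \ref{sec:pre} contains the preliminaries and the variational facts. The operator inequality is proved in Section \ref{sec:op}, and the remaining exponents are treated in Section \ref{sec:small}. Section \ref{sec:H} completes the proofs. Since $m=1$ is the theorem of Frank and Lieb, we assume $m\ge2$. The letter $C$ and the constants in $O(\cdot)$ are absolute.

\section{Preliminaries on $H$-type groups}\label{sec:pre}

Throughout we use the notation
$$
\alpha=D-s,\quad\beta=D+s,\quad c=p-1=\frac\alpha\beta,\quad a=\frac{n-1-s}2,\quad b=\frac{n+1+s}2 .
$$
Thus $a+b=n$, $b-a=s+1$, $\alpha=2a+m+1$ and $p'=2D/\alpha$.

\subsection{The Cayley transform}
The group law is $(v,z)(v',z')=(v+v',z+z'+\frac12[v,v'])$, where $z\cdot[v,v']=J_zv\cdot v'$ and $J_z^2=-|z|^2$. We write $J_1,\dots,J_m$ for the maps attached to an orthonormal basis of $\mathfrak z$. Primed quantities are evaluated at $x'$. Put
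$$
w=\zeta(x'^{-1}x),\quad \varrho=\tfrac12(v\cdot v',[v,v']),\quad\Omega=(y+y',z-z'),\quad d=\frac{2|w|}{|q||q'|},
$$
so that $w=(w_0,w_z)=\Omega+(-\varrho_0,\varrho_z)$. The Cayley transform $\xi=(\xi_v,\eta):N\to\mathbb S^{2n+m}$ is
$$
\xi_v=\frac{(q_0-J_z)v}{|q|^2},\qquad\eta=(\eta_0,\eta_z)=\Big(1-\frac{2q_0}{|q|^2},\frac{2z}{|q|^2}\Big).
$$
Let $\Sigma(z,z')=\sum_{j\ne l}z_jz_l'\,J_jv\cdot J_lv'$ and $\Phi(\eta,\eta')=1-2\eta\cdot\eta'+|\eta|^2|\eta'|^2$. Direct computation gives $4|\Omega|^2=|q|^2|q'|^2\Phi(\eta,\eta')$, whence $d\le3$, and
\begin{equation}\label{eq:ker}
\begin{aligned}
|q|^2|q'|^2\,\xi_v\cdot\xi_v'&=2\varrho_0\,q\cdot q'-2\varrho_z\cdot(zq_0'-q_0z')+\Sigma(z,z'),\\
|q|^2|q'|^2(1-\eta\cdot\eta')&=2(w_0+\varrho_0)\,q\cdot q'+2(w_z-\varrho_z)\cdot(zq_0'-q_0z').
\end{aligned}
\end{equation}
Since $\Sigma$ vanishes for $v=v'$, we have $|\Sigma|\le2|z||z'||v-v'|\min(|v|,|v'|)$. Subtracting the two identities, we get
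\begin{equation}\label{eq:hol}
1-\xi\cdot\xi'\le Cd^{1/2}.
\end{equation}
Let $d\sigma=\gamma(D)^{-1}|q|^{-2D}dx$. The map $X=(v/|q|,\eta)$ carries $\sigma$ to the uniform probability measure on $\mathbb S^{2n+m}$.

\subsection{The Fourier transform in the centre}
Take the Fourier transform in $z$ at $\mu=\lambda\omega$, with $\lambda>0$ and $|\omega|=1$. The dot product is extended bilinearly. Let $P_\pm=\frac12(1\pm iJ_\omega)$, $v_\pm=P_\pm v$, $A=\lambda^{-1/2}(\nabla_v+\frac\lambda2v)$ and $A_\pm=P_\pm A$. A dagger denotes the componentwise adjoint in $L^2(\mathfrak v)$. Define
$$
k=A_+^\dagger\cdot A_+,\qquad h=k-A_-^\dagger\cdot A_-,\qquad R=A_+\cdot A_- .
$$
Then $\cL=\lambda(2k+n)$. Let $\ell$ be the degree of spherical harmonics in $v$, and let $\ell_\pm=(\ell\pm h)/2$ be the bidegrees. The operators $k,\ell_\pm$ commute, $k\ge\ell_+$, and $R$ lowers $k$ by one and preserves $\ell_\pm$. We have the usual oscillator relations
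\begin{equation}\label{eq:osc}
\begin{gathered}
\sqrt\lambda\,v_\pm=A_\pm+A_\mp^\dagger,\qquad\lambda y=k+\tfrac12(n-h+R+R^\dagger),\\
R^\dagger R=r_k:=(k-\ell_+)(k+n-1+\ell_-),\qquad \lambda\partial_\lambda u(k)=\tfrac12[R-R^\dagger,u(k)].
\end{gathered}
\end{equation}

For $\nu>-1$, the Fourier transform of $|\zeta|^{-2\nu-m-1}$ is a multiple of $\int_\lambda^\infty e^{-\tau y}(\tau^2-\lambda^2)^\nu d\tau$. Twisted convolution with $e^{-\tau y}$ is the operator $(4\pi)^n(\tau-\lambda)^k(\tau+\lambda)^{-k-n}$. Write $t+\zeta=(t+y,z)$. Then convolution with $|t+\zeta|^{-2\nu-m-1}$ is a multiple of $I_t(k+\nu+1,k+n-\nu)$, where
$$
I_t(j,l)=\int_\lambda^\infty e^{-t\tau}(\tau-\lambda)^{j-1}(\tau+\lambda)^{-l}\,d\tau .
$$
Suppose $a>0$, and put $\kappa_k=\Gamma(k+a+1)/\Gamma(k+b)$ and
$$
\kappa=\lambda^{-s}\kappa_k,\qquad e_+=\frac{\kappa}{\lambda(k+a)},\qquad e_-=\frac\kappa{\lambda(k+b)},\qquad\chi=\frac{e_+e_-}\kappa .
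$$
Taking $t=0$ and integrating by parts, we find the following multipliers, up to a common positive factor:
\begin{equation}\label{eq:mult}
|w|^{-\alpha}\sim\kappa,\qquad w_0|w|^{-\alpha}\sim\tfrac{as}2(e_++e_-),\qquad w_z|w|^{-\alpha}\sim-i\omega\tfrac{as}2(e_+-e_-).
\end{equation}
Kummer's transformation \cite[13.2.40]{DLMF} reads
\begin{equation}\label{eq:kum}
(2\lambda)^{l-j}\Gamma(l)\Gamma(j)^{-1}I_t(j,l)=t^{l-j}I_t(l,j).
\end{equation}
With $(j,l)=(k+b,k+a+1)$ it gives the identity of Cowling and Haagerup \cite{CH},
\begin{equation}\label{eq:CH}
\int_N|w|^{-\alpha}|t+\zeta'|^{-\beta}dx'=\gamma(s)t^{-s}|t+\zeta|^{-\alpha}.
\end{equation}
The constant is read off as $x\to\infty$. By analyticity \eqref{eq:CH} holds for all $0<s<D$.

\subsection{Extremal pairs}
By \eqref{eq:CH}, the kernel $\cK=2^\alpha\gamma(D)\gamma(s)^{-1}d^{-\alpha}$ satisfies $\int\cK\,d\sigma'=1$. To $f$ and $g$ we attach $\phi=\gamma(D)^{1/p}|q|^\beta f$ and $\psi=\gamma(D)^{1/p}|q|^\beta g$. This is an isometry onto $L^p(\sigma)$, and the double integral in Theorem \ref{thm:HLS} equals $\Lambda(\phi,\cK\psi)$. The norm $M=\|\cK\|_{p\to p'}$ is finite \cite{FS} and at least $1$. We must show that $M=1$.

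Translations and dilations form a group $S=\{o=(x_0,t):x_0\in N,\ t>0\}$, which acts on pairs $(f,g)$ preserving both sides of the inequality. Put $B_o(x)=|t+w(x,x_0)|^2/t$. At $o=(0,1)$ we have $B_o=|q|^2$ and $\nabla_o\log B_o=-\xi$.

\begin{prop}\label{prop:var}
Extremal pairs exist. Let $\phi,\psi\ge0$ be an extremal pair with unit norms.
\begin{enumerate}
\item If $u$ maps $N$ into a Euclidean unit sphere and $\int u\phi^pd\sigma=0$, then $(u\phi,\cK u\psi)\le cM$.
\item After the action of an element of $S$ we have $\int\xi\phi^pd\sigma=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p\le r<2$ and let $\phi,\psi\geq0$ be a normalised extremal pair for $M_r=\|\cK\|_{r\to r'}$. Then $\cK\psi=M_r\phi^{r-1}$, and symmetrically. Write $u_\phi=\int u\phi^r d\sigma$. Summing the second variations along the components of $((u-u_\phi)\phi,(u-u_\psi)\psi)$ gives
\begin{equation}\label{eq:sv}
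(u\phi,\cK u\psi)\le M_r(r-1+u_\phi\cdot u_\psi).
\end{equation}
This proves (1).

By \eqref{eq:CH}, $\int d^{-\theta}d\sigma'$ is a finite constant for $0<\theta<D$. Truncation and Young's inequality then show that $\cK:L^r\to L^{r'}$ is compact for $r>p$. Let $\phi_r,\psi_r$ be an extremal pair, corresponding to $f_r,g_r$. Under $S$ the integral $\int\phi_r^rd\sigma$ becomes a multiple of $\int f_r^rB_o^{\beta r/2-D}dx$, while $(\phi_r,\cK\psi_r)$ is unchanged. Differentiating in $o$ gives $\xi_{\phi_r}+\xi_{\psi_r}=0$. By \eqref{eq:sv}, the kernel $\cK_1=(1-\xi\cdot\xi')\cK$ satisfies $(\phi_r,\cK_1\psi_r)\ge(2-r)M_r$.

By \eqref{eq:hol}, $\cK_1:L^p\to L^{p'}$ is compact. So along a sequence $r\downarrow p$ the $\phi_r$ have a nonzero weak limit $\phi$ in $L^p$, and $M_r\to M$. As $\cK:L^p\to L^1$ is compact, we may assume that $\cK\phi_r$ and $\cK\psi_r$, and hence $\phi_r$, converge almost everywhere. Lieb's lemma \cite[Lemma 2.7]{L} says that if a maximising sequence for a bounded operator $L^p\to L^{p'}$ converges a.e.\ to $\phi\neq0$, and the images converge a.e.\ to the image of $\phi$, then $\phi$ is a maximiser. This proves existence.

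Part (2) is the barycentre argument, as in \cite[Section 2]{ZY}. With $T_o=t+|q(x_0)|^2/t$ we have
\begin{equation}\label{eq:prop}
B_o/|q|^2\ge(CT_o)^{-1},\qquad B_o/|q|^2\ge T_o\min\big(|q|^{-2},\tfrac14d(\cdot,x_0)^2\big).
\end{equation}
The minimum is small only on a set of small measure, uniformly in $x_0$. So $\int\log(B_o/|q|^2)\phi^pd\sigma$ tends to infinity with $o$. Move its minimum point to $(0,1)$.
\end{proof}

\section{An operator inequality}\label{sec:op}

For a weight $u$ depending on $\lambda,k,\ell_\pm$, let $\|G\|_u^2=\int_{\R^m}(\hat G,u\hat G)_{L^2(\mathfrak v)}\,d\mu$. We drop the hats and write $\|G\|=\|G\|_\kappa$. By \eqref{eq:mult}, $\|f\|^2$ is a positive multiple of $(\phi,\cK\phi)$.

\begin{thm}\label{thm:op}
There is an absolute constant $C_0$ such that, if $a\ge C_0m^4$, then $\|\xi f\|^2\ge c\|f\|^2$ for all real $f\in L^p(N)$. Equality holds only for multiples of $|q|^{-\beta}$.
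\end{thm}

In this section $a\ge C_0m^4$ with $C_0$ large, and $\delta=m/\sqrt a$. Thus $m\delta$ is as small as we wish.

\subsection{The quadratic forms}
For $f\in C_0^\infty(N)$ put $g=f/|q|^2$ and $F[f]=qg$. For any vector function $F=(F_0,F_z)$, let $\cS$, $\cB_0$, $\cB_z$ be the forms whose kernels, normalised as in \eqref{eq:mult}, are $|w|^{-\alpha}$ times
$$
2\varrho_0F\cdot F',\qquad-2\varrho_z\cdot(F_zF_0'-F_0F_z'),\qquad\Sigma(F_z,F_z').
$$
Thus $\cS=\sum_i\|v_iF\|^2$ and $\cS\pm\cB_0+\cB_z=\|(F_0\mp J_{F_z})v\|^2$.

At frequency $\lambda\omega$ choose a basis of $\mathfrak z$ beginning with $\omega$. Put $F_\parallel=(F_0,F_1)$, $F_\pm=F_0\pm iF_1$, $F_\perp=(F_2,\dots,F_m)$, and
$$
\cN_\parallel=\|F_+\|_{e_+}^2+\|F_-\|_{e_-}^2,\qquad\cN_\perp=\|F_\perp\|^2_{e_++e_-},\qquad\cN=\cN_\parallel+\cN_\perp .
$$
By \eqref{eq:ker} and \eqref{eq:mult}, for $F=F[f]$ we have
\begin{align}
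\|f\|^2-\|\eta f\|^2&=\cZ(F),&\cZ&:=\cS+\cB_0+as\,\cN,\label{eq:Z}\\
\cT(f):=\frac{\|\xi f\|^2-c\|f\|^2}{1-c}&=\|\eta f\|^2+\cA(F),&\cA&:=\cS+\cB_0+\frac\beta{2s}\cB_z-\frac{\alpha a}2\cN .\label{eq:T}
\end{align}

Let $\nu_0=2(n-1)/\beta\ge1$. When $m=3$ we modify $\cA$. Write $\mathfrak v=\mathfrak v^+\oplus\mathfrak v^-$, where $J_1J_2=\pm J_3$ on $\mathfrak v^\pm$ and $\dim\mathfrak v^\pm=2n_\pm$. Put $\epsilon_0=(\nu_0-1)(n_+-n_-)/n$. In the definition of $\cA$ we add to $\cB_z$ the form with kernel $2\epsilon_0|w|^{-\alpha}(w_z-\varrho_z)\cdot(F_z\times F_z')$. This form vanishes on $F[f]$, since $w_z-\varrho_z=z-z'$, so \eqref{eq:T} remains true.

On $F_\parallel$ we have $\cZ=\cD+a(b-1)\cN_\parallel$ and $\cA=\cD-\frac{m+1}2a\,\cN_\parallel$, where
$$
\cD=\|v_+F_+\|^2+\|v_-F_-\|^2-a^2\cN_\parallel .
$$
For $l\ge2$ let $S_l=A_-^\dagger\cdot iJ_lA_+$. It changes $(k,\ell_+,\ell_-)$ to $(k-1,\ell_+-1,\ell_-+1)$. The terms which mix $F_\parallel$ and $F_\perp$ are built from
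\begin{equation}\label{eq:mix}
v_+\cdot\kappa J_lv_+=-is\,e_-S_l,\qquad v_-\cdot\kappa J_lv_-=-is\,S_l^\dagger e_- .
\end{equation}
Hence the only part of $\cA$ which may fail to preserve $\ell$ is its restriction to $F_\perp$.

\subsection{Estimates at a fixed frequency}
In this subsection $F$ is arbitrary. By homogeneity we take $\lambda=1$.

\begin{lem}\label{lem:cas}
Let $\Theta_l=S_l+S_l^\dagger$. Both $\sum_{l\ge2}\Theta_l^2$ and $\sum_{l\geq2}(S_l^\dagger S_l+S_lS_l^\dagger)$ are at most $4\ell_+\ell_-+2m\ell$. Consequently $\sum S_l^\dagger S_l\le Cm(\ell+1)\ell_+$ and $\sum S_lS_l^\dagger\le Cm(\ell+1)\ell_-$.
\end{lem}

\begin{proof}
The matrices $\frac12J_j$ and $\frac12J_jJ_l$, $j\neq l$, define a representation of $\mathfrak{so}(m+1)$ on $\mathfrak v$ with weights $(\pm\frac12,\dots,\pm\frac12)$. On harmonics of degree $\ell$, every highest weight therefore has first entry $\lambda_1\le\ell/2$. The operator $\frac14(h^2+\sum\Theta_l^2)$ is the difference of the Casimir operators of $\mathfrak{so}(m+1)$ and $\mathfrak{so}(m)$. By the interlacing of highest weights it is at most $\lambda_1(\lambda_1+m-1)$. This gives the first bound, and taking the part which commutes with $h$ gives the second. Finally, $S_l$ vanishes where $\ell_+=0$, and $S_l^\dagger$ where $\ell_-=0$.
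\end{proof}

Put $x_k=(k+a)(k+b)$ and $\Xi=ab/x_k$. Separating the cases $k\le b\sqrt a$ and $k>b\sqrt a$, we see that
\begin{equation}\label{eq:neg}
m/(k+a)\le2\delta(\Xi+1/b).
\end{equation}

\begin{lem}\label{lem:D}
Let $\pi_\pm=(b-1)\ell_\pm+a\ell_\mp+\ell_+\ell_-$, so that $\pi_\pm\ge\ell a$. Then $\cD\ge\sum_\pm\|F_\pm\|^2_{\pi_\pm e_\pm}$. In degree $\ell\le m$,
$$
\cD\ge(\ell-C\delta)a\,\cN_\parallel+(1-C\delta)\cP,\qquad\cP:=\frac{ab}4\sum_\pm\|F_\pm\|^2_{\Xi e_\pm}.
$$
\end{lem}

\begin{proof}
Fix $\ell_\pm$, and let $G_k^\pm$ be the $e_\pm$-norm of the component of $F_\pm$ at level $k$. Expanding with \eqref{eq:osc} and using the Cauchy--Schwarz inequality on the terms containing $R$, we obtain
$$
\cD\ge\sum_\pm\|F_\pm\|^2_{\pi_\pm e_\pm}+\sum_k\big(\sqrt{x_k}\,G^+_k-\sqrt{r_{k+1}}\,G^+_{k+1}\big)^2+\sum_k\big(\sqrt{x_k}\,G^-_k-\sqrt{r_k}\,G^-_{k-1}\big)^2 .
$$
Now use $(\sqrt x\,G-\sqrt r\,G')^2\ge\epsilon G^2-\epsilon r(x-\epsilon)^{-1}G'^2$ with $\epsilon=ab/2$. The resulting coefficients of $(G_k^+)^2$ and $(G_k^-)^2$ are
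$$
\epsilon\Big(1-\frac{r_k}{x_{k-1}-\epsilon}\Big)\qquad\text{and}\qquad\epsilon\Big(1-\frac{r_{k+1}}{x_{k+1}-\epsilon}\Big).
$$
For $\ell\le m$, both $x_{k-1}-r_k$ and $x_{k+1}-r_{k+1}$ equal $ab+O(m(k+n))$. So the coefficients are at least $\frac{ab}4\Xi-Cmab/(k+a)$, and \eqref{eq:neg} applies.
\end{proof}

Let $\cX$ be the part of $\cA$ which mixes $F_\parallel$ and $F_\perp$. It is the mixed part of $\frac\beta{2s}(\cB_0+\cB_z)-\frac\alpha{2s}\cB_0$, together with the extra term when $m=3$. By \eqref{eq:mix}, it contains $(F_+,S_l^\dagger e_-F_j)$ and $(F_-,e_-S_lF_j)$ with coefficients $O(b)$. It contains $(F_+,e_-S_lF_j)$ and $(F_-,S_l^\dagger e_-F_j)$ with coefficients $O(a)$. Here $j=l$ unless $m=3$. Note that $e_+(k)=e_-(k-1)$ and that $e_-$ is log-convex in $k$. So Lemmas \ref{lem:cas} and \ref{lem:D} give, in degree $\ell$,
\begin{equation}\label{eq:X}
|\cX|^2\le Cm(\ell+1)\,b\,\cD\,\cN_\perp .
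\end{equation}

\begin{lem}\label{lem:Z}
We have $\cZ\ge\frac12a(b-1)\cN$.
\end{lem}

\begin{proof}
Note that $a^2+as+\pi_\pm=(a+\ell_\pm)(b-1+\ell_\mp)$. Put $u_\pm=(\frac a2+\ell_\pm)(b-1)e_\pm$. We apply the first bound of Lemma \ref{lem:D} to $F_\pm$, and with both signs to each $F_l$, $l\geq2$. By \eqref{eq:mix}, it then suffices to show that
$$
s\Big|\sum_l\big(F_\pm,(e_-S_l+S_l^\dagger e_-)F_l\big)\Big|\le\|F_\pm\|^2_{u_\pm}+\|F_\perp\|^2_{u_\mp}.
$$
Let $\Pi=(\frac a2+\ell_+)(\frac a2+\ell_-)$ and $\varepsilon=(a+\ell)/\Pi$. We have $e_-(k)^2=(1+O(\frac1{k+a}))e_-(k-1)e_-(k+1)$ and $k\ge\ell_+$. Hence
$$
W_l:=s\,u_\mp^{-1/2}(e_-S_l+S_l^\dagger e_-)u_\pm^{-1/2}=\frac s{b-1}\big(\Theta_l+S_l\,O(\varepsilon)+S_l^\dagger\, O(\varepsilon)\big)\Pi^{-1/2},
$$
where the $O(\varepsilon)$ are functions of $k,\ell_\pm$. By Lemma \ref{lem:cas}, $\sum\Theta_l^2\le(4-a\varepsilon)\Pi$ and $\sum(S_l^\dagger S_l+S_lS_l^\dagger)\le4\Pi$. The operators shift $\ell_\pm$ by one, which changes $\varepsilon$ by a bounded factor. Therefore $\sum W_l^\dagger W_l\le4-a\varepsilon+C\varepsilon\le4$, as required.
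\end{proof}

The next lemma controls the part of $\cA$ which does not preserve $\ell$.

\begin{lem}\label{lem:A}
We have $\cA\ge-Cma\,\cN$.
\end{lem}

\begin{proof}
Let $\theta=a/(b-1)$, $\hat v=v-\theta\kappa^{-1}v\kappa$, and
$$
V_-=\kappa_{k+1}-\frac{\kappa_k^2}{\kappa_{k-1}}=\frac{se_-}{k+b-1},\qquad V_+=\kappa_{k-1}-\frac{\kappa_k^2}{\kappa_{k+1}}=\frac{se_+}{k+a+1}\ge V_- .
$$
The operator matrix $H_{ij}=\hat v_i^\dagger\kappa\hat v_j+\theta^2(V_+-V_-)A_{+i}A_{+j}^\dagger$ is nonnegative. From $[A_{\pm i},A_{\pm j}^\dagger]=(P_\pm)_{ij}$ we find
\begin{multline*}
H_{ij}=v_i\kappa v_j+\theta^2v_j\kappa v_i-\theta(v_iv_j\kappa+\kappa v_iv_j)+\theta^2\big((se_+-V_-)P_++se_-P_-\big)_{ij}\\
-\theta^2V_-(A_{+i}^\dagger A_{+j}+A_{+j}^\dagger A_{+i})+H'_{ij}.
\end{multline*}
Here $H'$ collects the terms in $A_{+i}A_{+j}$ and their adjoints, so it is symmetric in $i,j$ and traceless.

The forms $\cS,\cB_0,\cB_z$ are contractions of the matrix $v_i\kappa v_j$: the first uses its trace, and the other two its antisymmetric part. Let $\hat\cS,\hat\cB_0,\hat\cB_z$ be the same contractions of $H$. Then $\hat\cS\ge0$ and $\hat\cS\pm\hat\cB_0+\hat\cB_z\ge0$. By \eqref{eq:mult}, $|v|^2\kappa+\kappa|v|^2=2v\cdot\kappa v+2as(e_++e_-)$. It follows that
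$$
\cS=\frac{\hat\cS}{(1-\theta)^2}+a^2\|F\|^2_{e_++e_-}-\|F\|_u^2,\qquad\cB_0=\frac{\hat\cB_0}{1-\theta^2}+\frac{\|F_+\|^2_{u'}-\|F_-\|^2_{u'}}2,
$$
where
$$
u=\frac{a^2(2k+n)e_-}{(k+a)(k+b-1)}=O(ae_-),\qquad u'=\frac{a^2ns(k+b)e_-}{(n-1)(k+a)(k+b-1)}=a^2(e_+-e_-)+O(ae_-).
$$
If $m\ne3$, products of three distinct $J_j$ have trace zero, so $\cB_z=\hat\cB_z/(1-\theta^2)$. Hence
$$
\cA=\frac\beta{2s(1-\theta^2)}\Big[\nu_0\hat\cS+\frac{2s}\beta\hat\cB_0+\hat\cB_z\Big]+O(ma\,\cN).
$$
The bracket is nonnegative because $2s/\beta\le1\le\nu_0$.

If $m=3$, the bracket splits over $\mathfrak v^\pm$, and $\hat\cB_z$ has the coefficient $1\mp\epsilon_0$ on $\mathfrak v^\pm$. This lies in $[2s/\beta,\nu_0]$, so the bracket is again nonnegative. The traces of $J_1J_2J_3$ and the term $w_z\cdot(F_z\times F_z')$ leave a form in $F_\perp$ with weight
$$
\frac{n_+-n_-}n\Big[(a-2)a(e_+-e_-)-\frac{s+4}su'\Big]=O\Big(\frac{ab\,e_-}{k+a}\Big)=O(ae_+).
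$$
This form is $O(a\,\cN_\perp)$.
\end{proof}

\subsection{Biradial functions}

\begin{lem}\label{lem:rad}
There is $\epsilon=\epsilon(n,m,s)>0$ such that $\cT(f)\ge\epsilon\min_{t\in\R}\|f-t|q|^{-\beta}\|^2$ for all $f$ depending only on $|v|$ and $|z|$.
\end{lem}

\begin{proof}
View $\R^{m+1}=\R\oplus\mathfrak z$ inside the Clifford algebra with $z^2=-|z|^2$, so that $\eta=1-2q^{-1}$. Here $F_\perp=0$, so $\cT(f)=\|f\|^2-\frac{\beta a}2\cN$. By \eqref{eq:mult} this is a multiple of $(\phi,(\cK-\cK')\phi)$, where $\cK'$ is the symmetric operator on Clifford valued functions with kernel $\frac\beta s\,q^{-1}w\,\bar q'^{-1}\cK$.

For the function $(t+\zeta)|t+\zeta|^{-\beta-2}=-\beta^{-1}\nabla_\zeta|t+\zeta|^{-\beta}$, the components $F_\pm$ are obtained by inserting $(\tau\pm\lambda)/\beta$ in the integral $I_t$. So \eqref{eq:kum}, with $(j,l)=(k+b,k+a)$ and $(k+b+1,k+a+1)$, gives
$$
\int_Nw|w|^{-\alpha}\frac{t+\zeta'}{|t+\zeta'|^{\beta+2}}\,dx'=\frac s\beta\gamma(s)t^{-s-1}\frac{t+\zeta}{|t+\zeta|^\alpha}.
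$$
The constant is again read off at infinity. By central translation, this and \eqref{eq:CH} hold for $t\in\R^{m+1}$ with $t_0>0$, if the powers of $t$ are replaced by powers of $t_0$. Put $\bar u=(t-1)(t+1)^{-1}$ and $\Phi=\Phi(\eta,u)$. Then $t+\zeta=\frac12q(1-\eta\bar u)(t+1)$, and the two identities become
\begin{align*}
\cK\,\Phi^{-\beta/2}&=(1-|u|^2)^{-s}\Phi^{-\alpha/2},\\
\cK'\big[(1-\eta\bar u)\Phi^{-\beta/2-1}\big]&=(1-|u|^2)^{-s-1}(1-\eta\bar u)\Phi^{-\alpha/2}.
\end{align*}

By Gegenbauer's connection formula \cite[18.18.16]{DLMF},
$$
\Phi^{-\nu}=\sum_{j\ge l\ge0}(\nu)_j\big(\nu-\tfrac{m-1}2\big)_lZ_{jl}(\eta,u).
$$
Here $Z_{jl}$ is independent of $\nu$ and is a positive multiple of the reproducing kernel of the space of polynomials $|\eta|^{2l}Y(\eta)$, with $Y$ harmonic of degree $j-l$. Moreover
$$
(1-\eta\bar u)\Phi^{-\nu-1}=\Big(1+\frac{\mathsf D}{2\nu}\Big)\Phi^{-\nu},\qquad\mathsf D=\sum_{i=0}^m\mathbf e_i\,\bar\eta\,\partial_{\eta_i},
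$$
where $\mathbf e_0=1,\mathbf e_1,\dots,\mathbf e_m$ is the standard basis. By the splitting of harmonics into monogenics \cite{BDS}, $\mathsf D$ is diagonalisable on this space, with eigenvalues $2j$ and, if $j>l$, $2l-m+1$.

Expanding in $u$, we see that $\cK$ and $\cK'$ preserve the filtration of polynomials in $\eta$ by degree. Being symmetric, they act on orthogonal polynomials as they do on leading terms. Thus $\cK$ has the positive eigenvalue $(\frac\alpha2)_j(a+1)_l/((\frac\beta2)_j(b)_l)$, and the eigenvalues of $\cK'$ are this number times
$$
\frac{a\beta}{(l+a)(2j+\beta)}\qquad\text{and, if }j>l,\qquad\frac{a\beta}{(l+b)(2j+\alpha-2)}.
$$
Since $a\beta<b\alpha$, these ratios are uniformly less than $1$, except for $j=l=0$, where the ratio is $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:op}}
Let $f\in C_0^\infty(N)$ and $F=F[f]$.

\smallskip
\emph{Step 1: $F_z$ is controlled by $\eta f$.} By \eqref{eq:Z} and Lemma \ref{lem:Z}, every $G\in C_0^\infty(N)$ satisfies
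\begin{equation}\label{eq:con}
\|\eta G\|\le\|G\|,\qquad\|F[G]\|\le\|G\|,\qquad ab\,\cN(F[G])\le3\|G\|^2 .
\end{equation}
For the second bound, note that $2F[G]=((1-\eta_0)G,\eta_zG)$. The definition of $\eta$ gives, for $j,l\ge1$,
\begin{equation}\label{eq:id}
F_j=F_j[\eta_0f]+F_0[\eta_jf],\quad F_j[\eta_lf]=F_l[\eta_jf],\quad F_0-2g=F_0[\eta_0f]-\sum_{j\geq1}F_j[\eta_jf].
\end{equation}
By the first two identities, in a fixed basis of $\mathfrak z$,
\begin{equation}\label{eq:perp}
F_\perp=F_\perp[\eta_0f]-i\sum_j\omega_jF_\perp[\eta_jf]+\big(F_+[\eta_1f],\dots,F_+[\eta_mf]\big)_\perp .
\end{equation}
Therefore
\begin{equation}\label{eq:Fz}
ab\big(\cN_\perp+\|F_z\|^2_{e_-}\big)\le C\|\eta f\|^2 .
\end{equation}

\smallskip
\emph{Step 2: separation of the degrees.} Let $\rho=\rho(\ell)\in[0,1]$. Apply Lemma \ref{lem:A} to $(\rho F_\parallel,F_\perp)$. The difference between $\cA(F)$ and $\cA(\rho F_\parallel,F_\perp)$ preserves $\ell$. So $\cT(f)\ge\sum_\ell\cT_\ell(f_\ell)$, where $f_\ell$ is the component of degree $\ell$ and
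$$
\cT_\ell(f)=\|\eta f\|^2+(1-\rho^2)\big(\cD-\tfrac{m+1}2a\,\cN_\parallel\big)+(1-\rho)\cX-Cma(\rho^2\cN_\parallel+\cN_\perp).
$$
Take $1-\rho=\min(1,\epsilon_1a/(m(\ell+1)))$, where $\epsilon_1$ is a small absolute constant chosen before $C_0$. By \eqref{eq:X} and \eqref{eq:Fz},
$$
|\cX|\le C\big(m(\ell+1)\cD/a\big)^{1/2}\|\eta f\|,\qquad ma\,\cN_\perp\le Cmb^{-1}\|\eta f\|^2.
$$
In particular $(1-\rho)|\cX|\le\frac14(1-\rho)\cD+\frac14\|\eta f\|^2$.

Recall that $\cD\ge\ell a\,\cN_\parallel$, and let $\ell>m$. If $\rho=0$, then $\frac34\ell\geq\frac{m+1}2$. If $\rho>0$, then $(1-\rho)\ell\ge\epsilon_1a/(2m)$, which exceeds any prescribed multiple of $m$ once $C_0$ is large. In both cases
\begin{equation}\label{eq:high}
\cT_\ell(f)\ge\tfrac12\|\eta f\|^2,\qquad\ell>m.
\end{equation}
For $\ell\le m$ we have $\rho=0$ and
\begin{equation}\label{eq:low}
\cT_\ell(f)\ge(1-C\delta)\big(\|\eta f\|^2+\cD\big)-\tfrac{m+1}2a\,\cN_\parallel .
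\end{equation}
The form $\cT_0$ is invariant under rotations of $z$, and it equals $\cT$ on biradial functions. It remains to consider two cases:
\begin{itemize}
\item $1\le\ell\le m$, where we put $m'=m$;
\item $\ell=0$ and $f$ has mean zero on the spheres $|z|=\text{const}$, where we put $m'=m+2$.
\end{itemize}

\smallskip
\emph{Step 3: an uncertainty principle.} We claim that in both cases
\begin{equation}\label{eq:U}
4\|F_z\|^2+(1+C\delta)\cP\ge(2m'-C\delta)a^2b\|g\|_\chi^2 .
\end{equation}
By \eqref{eq:osc}, $-(g,(\lambda\partial_\lambda\chi) g)=(s+2)\Upsilon$, where
$$
\Upsilon=\|g\|_\chi^2+\Re\Big(g,\frac\chi{k+b+1}Rg\Big).
$$
We have $F_z=i\nabla_\mu g$. Expand $\|\partial_\lambda g+\frac12a^2b\lambda\kappa^{-1}\chi g\|^2\ge0$ and integrate by parts in $\R^m$. There is no contribution from $\mu=0$, because $s+2<n$. In the first case this gives
\begin{equation}\label{eq:U1}
4\|F_z\|^2\ge2m'a^2b\|g\|_\chi^2-2a^2b(s+2)\Upsilon-a^3b\|g\|^2_{\chi\Xi}.
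\end{equation}

In the second case $\kappa$ does not depend on $\omega$, so Poincar\'e's inequality on $\mathbb S^{m-1}$ gives $\|F_z\|^2\ge\|\partial_\lambda g\|^2+(m-1)\|g/\lambda\|^2$. Subtract $g/\lambda$ inside the square. The terms in $\|g/\lambda\|^2$ cancel, and we get \eqref{eq:U1} with the additional term $-4(g,\lambda^{-1}(\partial_\lambda\kappa)g)$ on the right. This term is nonnegative by \eqref{eq:osc}, since $(k+1)(k+n)\le(k+a+1)(k+b)$. So \eqref{eq:U1} holds in both cases.

In the $\chi$-norm, the off-diagonal entries of $\Upsilon$ have squared size
$$
\frac{r_{k+1}}{(k+a)(k+b+1)}=1-\Xi+O\Big(\frac m{k+a}\Big).
$$
Put $\mathcal E=\|g\|^2_{\chi(\Xi+1/b)}$. By \eqref{eq:neg}, $\Upsilon\ge\frac12\|g\|^2_{\chi\Xi}-C\delta\mathcal E$.

Let $W=\lambda\chi/(k+n/2)$. By \eqref{eq:osc} and \eqref{eq:neg}, $\Re(g,Wyg)=\Upsilon+O(\delta\mathcal E)$. Since $F_++F_-=2F_0$ and $F_0=g+yg$,
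$$
\cP\ge\tfrac12a^2b^2\|F_0\|_W^2\ge2a^2b^2\Re(g,Wyg).
$$
Hence both $2a^2b^2\Upsilon$ and $a^2b^2\|g\|^2_{\chi\Xi}$ are at most $(1+C\delta)\cP+C\delta a^2b\|g\|_\chi^2$. Insert this in \eqref{eq:U1}. As $s+2+a=b+1$, we obtain \eqref{eq:U}.

\smallskip
\emph{Step 4: the low degrees.} We show that $\cT_\ell(f)\ge\|f\|^2/(4b)$ in the two cases. We may assume that $\|f\|=1$ and $\cT_\ell(f)\le1/b$. Then \eqref{eq:con}, \eqref{eq:low} and Lemma \ref{lem:D} give
\begin{equation}\label{eq:apr}
\|\eta f\|^2+\cD+\cP\le Cm/b .
\end{equation}

For $\ell\le m$, Lemma \ref{lem:cas} shows that the mixed part of $\cZ(F[G])$ is $O(sm\,\cN)=O(m/a)\|G\|^2$. So $\cZ(F_\parallel[G])+\cZ(F_\perp[G])\le2\|G\|^2$. By \eqref{eq:osc} we also have
$$
\|v_-G\|^2=\|v_+G\|^2_{\lambda^{-s}\kappa_{k+1}}-s(G,he_-G)\le\|v_+G\|^2+sm\|G\|^2_{e_-}.
$$
With \eqref{eq:perp} this yields $\cZ(F_\perp)\le C\|\eta f\|^2$. Now \eqref{eq:Z} and \eqref{eq:apr} give
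$$
ab\,\cN_\parallel=1+O(\delta).
$$

Since $e_+-e_-\le(b\,\Xi/a)^{1/2}e_+$, the bound on $\cP$ gives $ab\|F_+\|^2_{e_+-e_-}=O(\delta)$. With \eqref{eq:Fz} we get $2ab\|F_0\|^2_{e_-}=1+O(\delta)$. Also $2F_0=f-\eta_0f$. By the last identity in \eqref{eq:id}, together with \eqref{eq:con} and \eqref{eq:apr}, we may replace $F_0$ by $2g$:
$$
8ab\|g\|^2_{e_-}=1+O(\delta),\qquad4\|g\|=1+O(\delta).
$$
As $e_-^2\le\kappa\chi$, the Cauchy--Schwarz inequality gives $4a^2b^2\|g\|_\chi^2\ge1-C\delta$.

Finally $\|\eta f\|^2\ge4\|F_z\|^2$. Combining \eqref{eq:low}, Lemma \ref{lem:D}, \eqref{eq:U} and \eqref{eq:apr}, we arrive at
$$
b\,\cT_\ell(f)\ge\frac{m'}2+\ell-\frac{m+1}2-Cm\delta\ge\frac12-Cm\delta\ge\frac14 .
$$

\smallskip
\emph{Conclusion.} Let $f^\flat$ be the biradial average of $f$. By Step 4, \eqref{eq:con} and \eqref{eq:high},
$$
\cT(f)\ge\cT(f^\flat)+\frac1{4b}\|\eta(f-f^\flat)\|^2 .
$$
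This inequality and Lemma \ref{lem:rad} extend to $L^p(N)$ by continuity, and together they prove the theorem. \qed

\section{The remaining exponents}\label{sec:small}

\begin{thm}\label{thm:small}
Suppose that $a<C_0m^4$ and that $n$ exceeds an absolute constant. Then every normalised nonnegative extremal pair is carried by an element of $S$ to $\phi=\psi=1$.
\end{thm}

In this section $L$ denotes a quantity $C(\log n)^C$ which may change from line to line. Since $\mathfrak v$ is a Clifford module, $m\le C\log n$. Hence $0<\alpha\le L$. We keep track of the factors $\alpha$, so that the argument is uniform as $\alpha\to0$.

\subsection{Entropy and concentration}
For $\phi\ge0$ on a probability space with $\|\phi\|_p=1$, write $\bar\phi=\int\phi$ and $E_\phi=(1-\bar\phi)/\alpha$. Since $\phi^c\ge1+c\log\phi$,
\begin{equation}\label{eq:ent}
\int(\phi^p-p\phi+c)=p\alpha E_\phi,\qquad\int(\phi\log\phi-\phi+1)\le CnE_\phi .
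\end{equation}

On a unit sphere of dimension comparable to $n$, a $1$-Lipschitz function $u$ of mean zero satisfies $\int e^{tu}\le e^{Ct^2/n}$. Suppose that $\int(\phi\log\phi-\phi+1)\le CnE$ and $\bar\phi\le1$. Then for such $u$, and for linear $l$ of norm one,
\begin{equation}\label{eq:conc}
\Big|\int u\phi\Big|\le C\sqrt E,\qquad\int l^2|\phi-\bar\phi|\le C\big(E+\sqrt{E/n}\big),\qquad\int|l|\,|\phi-\bar\phi|\le C\sqrt E .
\end{equation}
The first bound is the entropy inequality. The second follows from Young's inequality
$$
t|\phi-1|\le(\phi\log\phi-\phi+1)+(e^t-1-t)
$$
with $t$ a small multiple of $\min(1,\sqrt{nE})\,nl^2$. The third follows from the second, the Cauchy--Schwarz inequality and $\int|\phi-\bar\phi|\le C\min(1,\sqrt{nE})$.

\subsection{Proof of Theorem \ref{thm:small}}
Let $f,g\ge0$ be an extremal pair with unit norms.

\smallskip
\emph{Step 1: comparison with $\R^{2n}$.} Let $\alpha'=\alpha n/D$. Let $\xi_E=(v,y-1)/(1+y)\in\mathbb S^{2n}$ be the stereographic map, and put $x_E=\xi_E\cdot\xi_E'$. Let $\cK_E$ and $\cK_E'$ be the multiples of $(1-x_E)^{-\alpha'}$ and $(1-x_E)^{1-\alpha'}$ which fix the constants. By the Funk--Hecke formula, $(1-x_E)\cK_E=(1-c)\cK_E'$, and the eigenvalues of $\cK_E$ and $\cK_E'$ in degree $j$ are
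\begin{equation}\label{eq:FH}
\frac{(\alpha')_j}{(2n-\alpha')_j}\qquad\text{and}\qquad\frac{(\alpha'-1)_j}{(2n-\alpha'+1)_j}.
\end{equation}
Lieb's theorem \cite{L} states that $\|\cK_E\|_{p\to p'}=1$.

Let $\phi_E,\psi_E$ be the unit vectors of $L^p(\mathbb S^{2n})$ which correspond to $\|f(v,\cdot)\|_p$ and $\|g(v,\cdot)\|_p$. Young's inequality in $z$ gives, for any $u(v,v')\ge0$,
\begin{equation}\label{eq:Y}
\iint fg'\,|w|^{-\alpha}u\le\Lambda\,e^{\alpha L/n}\iint\phi_E\psi_E'\,\cK_E\,u .
\end{equation}
Indeed, the $L^{D/\alpha}$ norm of $|w|^{-\alpha}$ in $w_z$ is $e^{O(\alpha L/n)}w_0^{-\alpha'}$. By Stirling's formula, both $\Lambda$ and Lieb's constant for $w_0^{-\alpha'}$ equal $2^\alpha\gamma(D)^{\alpha/D}e^{O(\alpha L/n)}$.

By Hersch's lemma we may use $S$ to arrange that $\int\xi_Ef^p=0$. Apply \eqref{eq:Y} with $u=1$, and then with $u=1-x_E$ together with Proposition \ref{prop:var}(1). We obtain
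\begin{equation}\label{eq:M}
M\le1+\frac{\alpha L}n,\qquad(\phi_E,\cK_E\psi_E)\ge1-\frac{\alpha L}n,\qquad(\phi_E,\cK_E'\psi_E)\ge1-\frac{\alpha L}n .
\end{equation}

We claim that $\Delta:=1-\bar\phi_E\bar\psi_E\le\alpha L/n$. If $\alpha'\ge1$, then $0\le\cK_E'\le(1-1/\alpha')\cK_E$ in positive degrees. So $(\phi_E,\cK_E'\psi_E)\le1-\Delta/\alpha'$ by Lieb's theorem, and the claim follows.

If $\alpha'<1$, then $\cK_E'\le0$ in positive degrees, and $|\cK_E'|\le\cK_E$ in degrees $j\ge2$. By \eqref{eq:M}, $\psi_E-\phi_E$ has squared $\cK_E$-norm at most $\alpha L/n$. In particular $|\int\xi_E(\psi_E-\phi_E)|\le L/\sqrt n$. Also $|\int\xi_E\phi_E|\le\int|\phi_E-\phi_E^p|\le\Delta+c$. Writing $\psi_E=\phi_E+(\psi_E-\phi_E)$ in positive degrees, we get
$$
(\phi_E,\cK_E'\psi_E)\le1-\Delta+(\Delta\alpha L/n)^{1/2}+(\Delta+c)L/\sqrt n ,
$$
and the claim follows again.

\smallskip
\emph{Step 2: $f$ is close to a standard function.} Let $\hat\varrho=2\varrho/(|v||v'|)$. We have
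$$
|w|/|\Omega|\ge u_0:=\max\big(1-|\hat\varrho|,\tfrac14(1-x_E)\big),
$$
and $\cK_E=e^{O(\alpha L/n)}(1-x_E)^{-\alpha'}$. Hence
$$
\cK_E(1-u_0^\alpha)\le2(\cK_E-1)+\alpha L\big(|\hat\varrho|+|x_E|+1/n\big).
$$
To see this, use the first entry of the maximum when $|\hat\varrho|+|x_E|\le1/L$. Otherwise use the second entry and $1-u_0^\alpha\le2(1-u_0^{\alpha'})$.

By Step 1, $E_{\phi_E}\le L/n$. So \eqref{eq:ent} and \eqref{eq:conc}, on $\mathbb S^{2n}$ and on $\mathbb S^{2n-1}$, give $\int(|\hat\varrho|+|x_E|)\phi_E\le L/\sqrt n$ for each $v'$. By \eqref{eq:Y} with $u=1-u_0^\alpha$,
\begin{equation}\label{eq:Om}
\iint fg'\,|\Omega|^{-\alpha}\ge\Lambda(1-\alpha L/\sqrt n).
\end{equation}

The kernel $H=(yy')^{\alpha/2}|\Omega|^{-\alpha}$ is invariant on the hyperbolic space $\{(y,z):y>0\}$, with measure $y^{-m-1}dy\,dz$. For $r=p'$ and $r=p'/3$, a Beta integral shows that its $L^r$ norm in one variable is $\|H\|_r=2^{-\alpha}e^{O(\alpha L/n)}$. Moreover $\|H\|_{p'}^{p'}=\gamma(D)/c_n$, where $c_n=(4\pi)^n/\Gamma(n)$.

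Let $G$ be $c_n^{1/p}y^{D/p}$ times the average of $f$ over the direction of $v$. Then $\|G\|_p\le1$ and $\|HG\|_\infty\le\theta\|H\|_{p'}$, where
$$
\theta=\sup_{o\in S}\gamma(D)^{-1/p'}\int_NfB_o^{-\alpha/2}dx .
$$
By H\"older's and Young's inequalities, the left side of \eqref{eq:Om} is at most
$$
c_n^{2/p'}\|HG\|_{p'}\le c_n^{2/p'}\|HG\|_\infty^{1/2}\|HG\|_{p'/2}^{1/2}\le c_n^{2/p'}\big(\theta\|H\|_{p'}\|H\|_{p'/3}\big)^{1/2}\le\Lambda\,\theta^{1/2}e^{\alpha L/n}.
$$
So $\theta\ge1-\alpha L/\sqrt n$. By \eqref{eq:prop}, $B_o^{-\alpha/2}\to0$ weakly in $L^{p'}$ as $o\to\infty$, so the supremum is attained. Move the maximum point to $(0,1)$. Then
\begin{equation}\label{eq:cen}
E_\phi\le L/\sqrt n,\qquad\int\xi\phi\,d\sigma=0 .
\end{equation}

\smallskip
\emph{Step 3: cutting by height.} Let $\tau=n^{19/20}$, and put $\phi_1=\min(\phi,e^\tau)$, $\phi_0=\phi_1-\bar\phi_1$ and $\phi_2=\phi-\phi_1$. Suppose that $E_\phi\le E\le Ln^{-1/4}$. The entropy bound in \eqref{eq:ent} passes to $\phi_1$. So \eqref{eq:conc} applies to $\phi_1$ in the coordinates $X$, and $\|\phi_0\|_2^2\le Ce^\tau nE$.

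Where $\phi>e^\tau$, the function $\phi^p-p\phi$ is at least $\frac14c\tau\phi^p$ and at least $\frac12(\phi^p-\phi)$. Also $t^{1/p}-t\le Cc\,t^{9/10}$ on $[0,1]$. So \eqref{eq:ent} gives
\begin{equation}\label{eq:hi}
\|\phi_2\|_p\le Cn^{1/20}E^{9/10},\qquad\|\phi_2\|_p-\bar\phi_2\le C\alpha E^{9/10}.
\end{equation}

The vector $\tilde\varrho=2\varrho/(|q||q'|)$ is bilinear in $X,X'$. The quantity $d$ is a function of $(\eta,\eta',\tilde\varrho)$ which is smooth near the origin, and
$$
d=\Phi(\eta,\eta')^{1/2}+O(|\tilde\varrho|)=1+O(|\eta'|+|\tilde\varrho|)
$$
uniformly in $x$. By \eqref{eq:CH}, $d^{-\alpha}-1$ has $L^4(\sigma)$ norm at most $\alpha L$ in each variable. For fixed $x$, the set where $|\eta'|+|\tilde\varrho|>1/L$ has measure at most $e^{-n/L}$. Since $\phi_0$ has mean zero, \eqref{eq:conc} and the bound on $\|\phi_0\|_2$ give
\begin{equation}\label{eq:sup}
\|\cK\phi_0\|_\infty\le\alpha L\sqrt E .
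\end{equation}

Taking $E=E_\phi$, we get
$$
M=(\psi,\cK\phi)\le\bar\psi\bar\phi_1+\alpha L\sqrt{E_\phi}+M\|\phi_2\|_p .
$$
As $\bar\phi_1\le1-\bar\phi_2$ and $M\geq1$, \eqref{eq:hi} shows that $E_\psi\le L\sqrt{E_\phi}$. From now on let $E=E_\phi+E_\psi$. Then $E\le Ln^{-1/4}$, so the estimates of this step hold for $\psi$ as well.

\smallskip
\emph{Step 4: conclusion.} Using a smooth cutoff at the scale $1/L$, write $\cK$ as a constant plus $k_1+k_2$. Here $k_1(\eta,\eta',\tilde\varrho)$ has $C^3$ norm at most $\alpha L$, and $\|k_2\|_{L^2(\sigma\times\sigma)}\le\alpha e^{-n/L}$.

Differentiate $k_1\phi_0$ in $X$ along a unit vector, and expand the integrand to first order in $X'$. The constant term integrates to zero. The remainder is bounded by $\alpha L$ times a sum of at most $L$ squares of linear functions of $X'$, each of norm at most one. So by \eqref{eq:conc},
$$
\operatorname{Lip}(k_1\phi_0)\le\alpha L\Big(\Big|\int X\phi_0\Big|+E+\sqrt{E/n}\Big).
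$$
Each component of $X-\xi$ is bounded by a sum of squares of the same kind, because $|q/|q|-(1,0)|\le C|\eta|$. By \eqref{eq:cen}, $|\int\xi\phi_0|\le\bar\phi_2$. Using \eqref{eq:conc} again, now also for $\psi_1$, we obtain
$$
|(\psi_0,\cK\phi_0)|\le\alpha L\sqrt E\big(n^{1/20}E^{9/10}+\sqrt{E/n}\big).
$$

Now expand
$$
M=\bar\phi\bar\psi+(\psi_0,\cK\phi_0)+(\psi_2,\cK\phi_0)+(\phi_2,\cK\psi_0)+\big[(\psi_2,\cK\phi_2)-\bar\phi_2\bar\psi_2\big].
$$
The first term is at most $1-\alpha E/2$. The third and fourth are at most $\alpha Ln^{1/20}E^{7/5}$, by \eqref{eq:hi} and \eqref{eq:sup}. The bracket is at most $M\|\phi_2\|_p\|\psi_2\|_p-\bar\phi_2\bar\psi_2\le C\alpha n^{1/20}E^{9/5}$, by \eqref{eq:M} and \eqref{eq:hi}. Since $E^{2/5}\le Ln^{-1/10}$,
$$
1\le M\le1-\alpha E\big(\tfrac12-Ln^{-1/20}\big).
$$
For large $n$ this forces $E=0$, that is, $\phi=\psi=1$. \qed

\section{Hardy and trace Hardy inequalities}\label{sec:H}

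\begin{proof}[Proof of Theorem \ref{thm:HLS}]
Extremal pairs exist by Proposition \ref{prop:var}. As the kernel is positive, their members have constant phase, so we may take them nonnegative with unit norms. If $a<C_0m^4$ we apply Theorem \ref{thm:small}.

If $a\ge C_0m^4$, the kernel is positive definite by \eqref{eq:mult}, so $f=g$. By Proposition \ref{prop:var}, after the action of $S$ we have $\|\xi f\|^2\le c\|f\|^2$. By Theorem \ref{thm:op}, $f$ is then a multiple of $|q|^{-\beta}$. In both cases $M=(1,\cK1)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H}]
For $0<s<n+1$, the operator $\cL_s^{-1}$ has the kernel $c_{n,m,s}|w|^{-\alpha}$, where
$$
c_{n,m,s}=\frac1{C_H\gamma(s)}=\frac{\Gamma(\frac{n+1-s}2)\Gamma(\frac{D-s}2)}{2^{n+1+s}\pi^{n+(m+1)/2}\Gamma(s)};
$$
see \cite{CH} and \cite[Lemma 2.2]{WY}. By Theorem \ref{thm:HLS}, its norm from $L^p$ to $L^{p'}$ is $c_{n,m,s}\Lambda=1/C_S$. By duality $(\cL_sf,f)\ge C_S\|f\|_{p'}^2$, with equality exactly when $\cL_sf$ is an extremal of Theorem \ref{thm:HLS}. By \eqref{eq:CH} these $f$ are the stated ones. The rest is H\"older's inequality and its case of equality.
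\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tr}]
The kernel of $\cL_{s+j}^{-1}$ on $N'$ is $c_{n+j,m,s+j}|w|^{-\alpha}$, with the same $\alpha$. On $N\times N$ it equals $(4\pi)^{-j}\Gamma(s)/\Gamma(s+j)$ times the kernel of $\cL_s^{-1}$. For $G\in L^p(N)$, regarded as a measure on $N'$, the Cauchy--Schwarz inequality gives
$$
\Big|\int_NuG\,dx\Big|^2\le(\cL_{s+j}u,u)\,\frac{\Gamma(s)}{(4\pi)^j\Gamma(s+j)}\,\frac{\|G\|_p^2}{C_S}.
$$
Duality and H\"older's inequality give the corollary. For $V=|q|^{-2s}$, all these inequalities are equalities when $G=|q|^{-\beta}$ and $u\in H^{s+j}(N')$ is the potential of $G$.
\end{proof}

\end{document}
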